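\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}{Fact}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\fH}{\mathfrak{H}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calZ}{\mathcal{Z}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\pt}{pt}

\begin{document}
\title{Undecidability of the Sperner Capacity and of the Low-Noise Limit of Erasure Decoding}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider erasure decoding in which undetected errors are forbidden altogether. As the noise becomes weak, the best achievable rate converges to the Sperner capacity of the channel graph, the directed version of Shannon's zero-error capacity. It is shown that no algorithm can decide whether the Sperner capacity of a finite directed graph exceeds $\log 3$. The problem is equivalent to the halting problem. Comparison with a given threshold remains undecidable for graphs that are undirected outside a set of $34$ vertices. The same question for the zero-error capacity of a compound channel with two states is also undecidable. The main tool is a construction that turns every infeasibility proof for a submodular linear program into an error-detecting code.
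\end{abstract}

\begin{IEEEkeywords}
Erasure decoding, Undetected error, Sperner capacity, Zero-error capacity, Undecidability.
\end{IEEEkeywords}

\section{Introduction}

\subsection{Background and Related Works}
A decoder with an erasure option can trade erasures against undetected errors. Forney~\cite{forney} found the optimal decoder and bounded both error exponents. Somekh-Baruch and Merhav~\cite{sbm} later determined the exponents of random codes exactly. Cao and Tan~\cite{caotan} did so for random superposition codes on the asymmetric broadcast channel, and reduced the evaluation to convex programs. These results describe particular ensembles. They leave open whether the best codes admit a comparable description.

This paper concerns the end of Forney's trade-off at which the undetected error probability is zero. The largest rate at which erasures can still be made rare is the zero-undetected-error capacity. It equals the ordinary capacity for some channels~\cite{ps,cn}, but single-letter random coding is in general suboptimal~\cite{acz}. Ahlswede, Cai and Zhang~\cite{acz} proved that its low-noise limit is at least the Sperner capacity~\cite{gkv} of the channel graph. Bunte, Lapidoth and Samorodnitsky~\cite{bls} proved equality. Sperner capacity also governs zero-error transmission over compound channels~\cite{nr}, and for undirected graphs it is the Shannon capacity~\cite{shannon,lovasz}. The best known converse methods for directed graphs include rank bounds~\cite{haemers,cfgls,alon}.

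Alon and Lubetzky~\cite{al} showed that no fixed number of graph powers determines the Shannon capacity even approximately, and they raised the question of deciding whether it exceeds a given value. To our knowledge, this question has been open for both undirected and directed graphs. Existing impossibility results concern other models. Boche and Deppe~\cite{bd} treat channels whose entries are given by approximation programs, so that even the channel graph cannot be read off from the input. Undecidability is also known for channels with memory~\cite{epg}, for networks~\cite{li}, and for one-shot zero-error capacities assisted by entanglement~\cite{bmz,dm}.

\subsection{Main Contributions}
We settle the directed case. From any Turing machine we construct a finite directed graph whose Sperner capacity is exactly $\log3$ if the machine runs forever, and larger if it halts. We then show that undecidability persists when all the one-way transitions are confined to a fixed graph on $34$ vertices.

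The main technical contribution is Proposition~\ref{prop:lp}, which constructs codes from linear programming duality. The other ingredients adapt known ideas. The linear program is of the type used for index coding by Blasiak, Kleinberg and Lubetzky~\cite{bkl}. Group presentations are encoded in Dowling geometries~\cite{dowling}, as in the undecidability results for matroids of K\"uhne and Yashfe~\cite{ky}. B\'erczi \emph{et al.}~\cite{berczi} discovered that iterated tensor products with the three-point line force a matroid to be representable over a skew field. Proposition~\ref{prop:word} is a variant of that idea, for which we give a direct proof. Our converse is a directed form of the tracial Haemers bound of Gao, Gribling and Li~\cite{ggl}.

\subsection{Motivation, Significance, and Insights}
Each of our graphs contains three symbols on which a constant composition code achieves the rate $\log 3$. We show that no algorithm can tell whether this simple scheme is optimal. Thus the passage from a random ensemble to the best code meets an obstruction even for memoryless point-to-point channels that are almost noiseless.

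The reason is a new relation between converses and codes. Submodularity is normally used to prove that something is impossible. Here we take a proof by submodularity that \emph{a rank bound cannot exist}, and convert it step by step into \emph{a code that beats that bound}. Such proofs can simulate any derivation in a finitely presented group.

\subsection{Examples}
If a binary link can turn $0$ into $1$ but never $1$ into $0$, a constant weight code detects every error and has rate tending to $\log2$. If a ternary link permits the transitions $0\to1\to2\to0$, the best rate is still $\log2$, by a rank bound~\cite{cfgls}. Each answer specifies the best rate of a retransmission scheme that never accepts a corrupted packet. Our result concerns the same design problem for a general finite list of permitted transitions.

\section{Problem Formulation}

\subsection{Notation}
Logarithms are natural. Superscripts number the terms of a list, and subscripts number the coordinates of a word. For a set $A$ and an element $p$, we abbreviate $A\cup\{p\}$ to $A+p$. The family of all subsets of $P$ is $2^P$.

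\subsection{System Model}
An \emph{error graph} $G$ is a finite alphabet $\calX$ with a reflexive relation $\to$. The meaning of $x\to y$ is that $x$ may be received as $y$. If $x\to y$ fails, we write $x\dashv y$ and say that $x$ is \emph{separated from} $y$. Separation need not be symmetric. A transition $x\to y$ is \emph{one-way} if $y\dashv x$. For words $x,y\in\calX^n$, we write $x\dashv y$ if $x_i\dashv y_i$ for some $i$.

For $0<\epsilon<1$, let $W_\epsilon$ be the memoryless channel that turns $x$ into each $y\ne x$ with $x\to y$ with probability $\epsilon/|\calX|$, and otherwise outputs $x$.

\subsection{Definitions of Error Probabilities and Capacities}
A decoder outputs either a message or an erasure. The undetected error probability $e^{\mathrm u}$ is the probability of a wrong message. The total error probability $e^{\mathrm t}$ also counts erasures. The \emph{zero-undetected-error capacity} $C_{0\mathrm u}(W)$ is the supremum of the rates achievable with $e^{\mathrm u}=0$ and $e^{\mathrm t}\to0$.

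A code in $\calX^n$ is \emph{error-detecting} if $x\dashv y$ for every ordered pair of distinct codewords. Let $N(G,n)$ be the largest size of such a code. Products of error-detecting codes are error-detecting, so the \emph{Sperner capacity} satisfies\footnote{Part of the literature attaches this number to the complementary graph.}
\begin{equation}\label{eq:def}
\Sigma(G):=\lim_{n\to\infty}\frac1n\log N(G,n)=\sup_n\frac1n\log N(G,n).
\end{equation}
If $G$ has no one-way transition, this is the logarithm of its Shannon capacity. For every error graph~\cite{acz,bls},
\begin{equation}\label{eq:bls}
\lim_{\epsilon\to0}C_{0\mathrm u}(W_\epsilon)=\Sigma(G).
\end{equation}

A list $x^1,\dots,x^M$ in $\calX^n$ is \emph{triangular} if $x^s\dashv x^t$ whenever $s<t$. Every ordering of an error-detecting code is triangular. Conversely, a triangular list gives the standard bound
\begin{equation}\label{eq:tri}
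\Sigma(G)\ge\frac1n\log M .
\end{equation}
Indeed, at least $M^k/(kM)$ of the concatenations $x^{s_1}\cdots x^{s_k}$ share one value of $s_1+\dots+s_k$. Two distinct index tuples $s,t$ with equal sums have $s_j<t_j$ for some $j$. These concatenations therefore form an error-detecting code, and we let $k\to\infty$.

\section{Main Results and Discussions}

\subsection{Main Results}
\begin{theorem}\label{thm:one}
There is an algorithm that, given a Turing machine $\mathsf M$, outputs an error graph $G$ such that
\begin{align*}
\Sigma(G)&=\log3\quad\text{if $\mathsf M$ does not halt},\\
\Sigma(G)&>\log3\quad\text{if $\mathsf M$ halts}.
\end{align*}
\end{theorem}
The proof is given in Section~\ref{sec:one}. By~\eqref{eq:def}, the inequality $\Sigma(G)>\log3$ always has a finite code as a witness. Deciding it is therefore equivalent to the halting problem.

\begin{theorem}\label{thm:two}
No algorithm decides, given an error graph $G$ and an integer $r$, whether $\Sigma(G)>\log r$. This holds even if $G$ has $r$ symbols that are pairwise separated in both directions, and all its one-way transitions lie within a set of $34$ symbols.
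\end{theorem}
The proof is given in Section~\ref{sec:two}. The following consequences of Theorem~\ref{thm:one} are proved in Appendix~\ref{app:cor}.

\begin{corollary}\label{cor}
\begin{enumerate}
\item It is undecidable, given $G$, whether $\lim_{\epsilon\to0}C_{0\mathrm u}(W_\epsilon)>\log3$.
\item Consider a compound channel consisting of two memoryless channels with rational entries, with the state unknown to both terminals. It is undecidable whether its zero-error capacity exceeds $\log3$, even if each of the two channels alone reveals its input.
\item Among graphs with $\Sigma(G)>\log3$, the least $n$ with $N(G,n)>3^n$ is not bounded by any computable function of $|\calX|$.
\item If ZFC set theory is consistent, there is an explicit graph for which $\Sigma(G)=\log3$ is true but unprovable in ZFC.
\end{enumerate}
\end{corollary}

\subsection{Discussion of Main Results}
\begin{itemize}
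\item The first-order theory of the real field is decidable. Hence no linear, semidefinite or polynomial program that can be computed from $G$ has the value $e^{\Sigma(G)}$ for all $G$. Under Schanuel's conjecture the real exponential field is decidable too~\cite{mw}. In that case the same conclusion holds for finite optimizations of entropies and divergences, such as those in~\cite{sbm,caotan}.

\item The obstruction is inherited by the asymmetric broadcast channel. If both receivers see the channel $W$, then the closure of the set of rate pairs achievable with $e^{\mathrm u}=0$ and $e^{\mathrm t}\to0$ is given by $R_1+R_2\le C_{0\mathrm u}(W)$.

\item Three questions remain open. First, the one-way transitions are essential to Proposition~\ref{prop:lp}, so we do not settle the purely undirected case. Second, we give no computable lower bound on the gain in the halting case, so approximation of $\Sigma(G)$ to a prescribed accuracy is not ruled out. Third, Part~1 of Corollary~\ref{cor} concerns the limit $\epsilon\to0$ and not a fixed noise level.
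\end{itemize}

\section{Constructing Codes via Linear Programming}\label{sec:lp}
It is convenient to present error graphs in the following form. A \emph{system} $\fS$ consists of a finite set $P$ of \emph{points} and a set of \emph{letters}. A letter is a pair $x=(p,F)$ with $p\in P$ and $F\subseteq P\setminus\{p\}$. We call $p=\pt(x)$ its point and $F$ its \emph{kernel}. The letters are the symbols of an error graph, with
\[
(p,F)\dashv(p',F')\iff p\in F'.
\]
One may think of $p$ as a vector and of $F$ as the zero set of a functional that does not vanish at $p$.

The product $\fS\times\fS'$ has the points $P\times P'$. Its letters are pairs of letters. The pair formed from $(p,F)$ and $(p',F')$ has the point $(p,p')$ and the kernel $(F\times P')\cup(P\times F')$. Thus separation in a product means separation in some factor.

The \emph{three-point line} $\fD$ has the points $0,1,*$ and the six letters $v/v':=(v,\{v'\})$, where $v\ne v'$. For example, $0/1\dashv{*/0}$, but $*/0$ is not separated from $0/1$.

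A \emph{rank function of size $\rho$} on $\fS$ is a map $h:2^P\to\mathbb R$ with $h(\emptyset)=0$ that satisfies
\begin{align}
h(A')-h(A)&\ge0 &&\text{if }A\subsetneq A',\label{eq:mono}\\
h(A+p)-h(A)&\ge1 &&\text{if $(p,F)$ is a letter and }A\subseteq F,\label{eq:dec}\\
h(A)+h(A')-h(A\cup A')-h(A\cap A')&\ge0 &&\text{if $A,A'$ are incomparable},\label{eq:sub}\\
h(\emptyset)-h(P)&\ge-\rho.\label{eq:size}
\end{align}
For comparable sets, \eqref{eq:sub} holds trivially. If the points really are vectors in a space of dimension $\rho$, then the dimension of the span is such a function.

\begin{proposition}\label{prop:lp}
Suppose that $\fS$ has a triangular list of $\rho$ letters but no rank function of size $\rho$. Then, for some $m$, the system $\fS\times\fD^m$ has a triangular list of more than $\rho2^m$ letters.
\end{proposition}

\begin{IEEEproof}
Fix a triangular list $x^1,\dots,x^\rho$ in $\fS$.

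\emph{Step 1: Partial codes.} A \emph{basis} of $\fD^m$ is a set $\calB$ of $2^m$ letters that are pairwise separated in both directions. An example is $\{0/1,1/0\}^m$. A \emph{partial code} consists of a basis $\calB$ of some $\fD^m$, a triangular list $\sigma$ in $\fS\times\fD^m$, and \emph{labels} $A_b\subseteq P$ for $b\in\calB$, such that
\begin{equation}\label{eq:inv}
d\dashv b\quad\text{or}\quad\pt(x)\in A_b\qquad\text{for all terms $(x,d)$ of $\sigma$ and all $b\in\calB$.}
\end{equation}
Its \emph{excess} is $|\sigma|-\rho2^m$. Our goal is a positive excess.

Starting from an empty list, we can \emph{fill} any chosen basis elements $b$: we list $(x^1,b),\dots,(x^\rho,b)$ and set $A_b=P$. Unfilled elements may be labeled arbitrarily. This always gives a partial code. Let $\sigma_0$ denote the list obtained by filling all of $\calB$. It has excess zero.

Let $\nu:2^P\to\{0,1,2,\dots\}$ and $\xi\in\mathbb Z$. Call $(\nu,\xi)$ \emph{realizable} if, for some integer $\lambda\ge1$, there is a partial code with excess at least $\lambda\xi$ in which each set $A$ labels at least $\lambda\nu(A)$ basis elements. We call $\lambda$ the scale. Filling all but $\sum_A\nu(A)$ elements of a large basis shows that
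\begin{equation}\label{eq:start}
\Big(\nu,\ -\rho\sum_A\nu(A)\Big)\ \text{ is realizable for every $\nu$.}
\end{equation}

\emph{Step 2: Executing an inequality.} Write any one of \eqref{eq:mono}--\eqref{eq:sub} as $\sum_A\mu(A)h(A)\ge\gamma$. We claim:
\begin{equation}\label{eq:move}
\text{if $(\nu,\xi)$ is realizable and $\nu\ge2$ everywhere, then $(\nu+\mu,\xi+\gamma)$ is realizable.}
\end{equation}
Take a partial code that realizes $(\nu,\xi)$ at scale $\lambda$.

For~\eqref{eq:mono}, enlarge $\lambda$ labels from $A$ to $A'$.

For~\eqref{eq:dec}, choose $\lambda$ elements $b$ with label $A$. For each of them, append $((p,F),b)$ to $\sigma$ and change the label to $A+p$. The list stays triangular by~\eqref{eq:inv}, since $A\subseteq F$. Property~\eqref{eq:inv} is preserved because $b$ is separated from every other basis element. The excess grows by $\lambda$.

For~\eqref{eq:sub}, choose sets $U,I\subseteq\calB$ of $2\lambda$ elements each, with labels $A\cup A'$ on $U$ and $A\cap A'$ on $I$. We build a list in $\fS\times\fD^m\times\fD^m\times\fD$ in two stages.
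\begin{enumerate}
\item For each $a\in\calB$ in turn, run through $\sigma$ if $a\in U$, and through $\sigma_0$ otherwise. For each term $(x,d)$, output $(x,a,d,0/1)$.
\item For each $b\in\calB$ in turn, run through $\sigma$ if $b\in I$, and through $\sigma_0$ otherwise. For each term $(x,d)$, output $(x,d,b,c/0)$. Here $c=*$ if $b\in I$ and $\pt(x)\in A\setminus A'$, and $c=1$ otherwise.
\end{enumerate}
This list is triangular. Each run is triangular, and different runs in one stage are separated by their basis elements. Every first-stage term is separated from every second-stage term in the last coordinate.

Fix $(a,b)\in\calB^2$ and define
\[
A^{(1)}_{ab}:=\begin{cases}A_b,&a\in U,\\ P,&a\notin U,\end{cases}
\qquad
A^{(2)}_{ab}:=\begin{cases}A_a,&b\in I,\\ P,&b\notin I.\end{cases}
\]
Consider a term of stage $i$ whose two middle components are not separated from $(a,b)$. By~\eqref{eq:inv}, its first component has its point in $A^{(i)}_{ab}$. Only these terms need to be checked when we label a basis element of the form $(a,b,\cdot)$. We choose two such elements as follows.
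\begin{itemize}
\item Let $(a,b)\notin U\times I$. Take $(a,b,1/0)$ with label $A^{(2)}_{ab}$, and $(a,b,0/1)$ with label $A^{(1)}_{ab}$. The first label is valid because all first-stage terms are separated from $1/0$. If $b\notin I$, the second label is valid because the relevant second-stage terms have $c=1$ and are separated from $0/1$. If $b\in I$, then $a\notin U$, so the second label is $P$ and is valid trivially.
\item Let $(a,b)\in U\times I$. Take $(a,b,*/1)$ with label $A$, and $(a,b,1/{*})$ with label $A'$. The relevant first-stage points lie in $A\cap A'$, and the relevant second-stage points lie in $A\cup A'$. A second-stage term that is not separated from $*/1$ has $c=*$, so its point lies in $A$. One that is not separated from $1/{*}$ has $c=1$, so its point lies in $A'$.
\end{itemize}
These $2^{2m+1}$ letters form a basis, so we have a partial code. Its list contains $4\lambda$ copies of $\sigma$ and otherwise only copies of $\sigma_0$. Its excess is therefore at least $4\lambda^2\xi$. Apart from additional labels $P$, its labels are $4\lambda$ copies of the old labels, in which $4\lambda^2$ pairs $(A\cap A',A\cup A')$ have been replaced by $(A,A')$. It realizes $(\nu+\mu,\xi)$ at scale $4\lambda^2$. This proves~\eqref{eq:move}.

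\emph{Step 3: Duality.} The inequalities \eqref{eq:mono}--\eqref{eq:size} are unchanged if a constant is added to $h$. They are therefore infeasible even without the condition $h(\emptyset)=0$. By Farkas' lemma, some combination of them with nonnegative integer weights has left side identically zero and right side at least $1$. Suppose that it uses~\eqref{eq:size} exactly $t$ times and the other inequalities $L$ times in total. Executing these $L$ inequalities once constitutes a \emph{round}. A round lowers $\nu(\emptyset)$ by $t$, raises $\nu(P)$ by $t$, leaves the other values of $\nu$ unchanged, and raises $\xi$ by at least $\rho t+1$.

Start from~\eqref{eq:start} with $\nu(A)=L+2$ for $A\ne\emptyset$ and $\nu(\emptyset)=L+2+Kt$. Perform $K$ rounds. Each round begins with $\nu\ge L+2$, and each inequality lowers any value of $\nu$ by at most one. Hence~\eqref{eq:move} applies throughout. At the end,
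\[
\xi\ge-\rho\big((L+2)2^{|P|}+Kt\big)+K(\rho t+1)=K-\rho(L+2)2^{|P|},
\]
which is positive for large $K$.
\end{IEEEproof}

\section{A Numerical Example}
Consider the pentagon on $\{1,\dots,5\}$, with $i$ separated from $i\pm1$ modulo $5$. View it as a system with the letters $(i,\{i-1,i+1\})$. It has no rank function of size $2$, because
\[
2h(P)\ge h(\{1,3\})+h(\{3,5\})+2\ge h(\{1,3,5\})+h(\{3\})+2\ge5.
\]
This proof uses submodularity once. It translates into the triangular list
\[
(3,\,0/1),\quad(1,\,{*/0}),\quad(5,\,1/0),\quad(2,\,{*/1}),\quad(4,\,1/{*})
\]
in the product of the pentagon with $\fD$. The first term accounts for the intersection $\{3\}$, and the next two for the union. At that stage the basis elements $*/1$ and $1/{*}$ carry the labels $\{1,3\}$ and $\{3,5\}$, which allows the last two terms.

The product therefore has Sperner capacity at least $\log5\approx1.609$. Its factors have the capacities $\log\sqrt5$~\cite{lovasz} and $\log2$ (by Lemma~\ref{lem:sum} below), whose sum is about $1.498$.

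\section{Proof of Theorem~\ref{thm:one}}\label{sec:one}
We first collect the required properties of rank functions. We then relate them to the word problem, and finally construct the graph.

\subsection{Regular Systems and Representations}
Let $h$ be a rank function of size $\rho$. Repeated use of~\eqref{eq:dec} along a triangular list of $k$ letters gives
\begin{align}
h(A)&\ge k&&\text{if $A$ contains all the points of the list},\label{eq:low}\\
h(A)&\le\rho-k&&\text{if $A$ lies in all the kernels of the list}.\label{eq:up}
\end{align}
Call a system \emph{$\rho$-regular} if each point is the point of the first letter of some triangular list of length $\rho$. In that case, \eqref{eq:low} and~\eqref{eq:up} give $h(P)=\rho$ and $h(\{p\})=1$ for all $p$. In particular, $h(A)\le|A|$. A product of triangular lists is triangular in the lexicographic order. Hence the product of a $\rho$-regular system and a $\rho'$-regular system is $\rho\rho'$-regular.

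We say that $A$ \emph{spans} $B$ if $h(A\cup B)=h(A)$. By monotonicity and submodularity, taking all the points spanned by a set is a closure operation that preserves $h$. The system $\fD$ is $2$-regular. Under a rank function of size $2$, any two of its points span the third.

\begin{lemma}\label{lem:fiber}
Let $\fS$ be $\rho$-regular, let $\fS'$ be $\rho'$-regular, and let $h$ be a rank function of size $\rho\rho'$ on $\fS\times\fS'$. For every point $p'$ of $\fS'$, the map $A\mapsto h(A\times\{p'\})$ is a rank function of size $\rho$ on $\fS$.
\end{lemma}
\begin{IEEEproof} See Appendix~\ref{app:fiber}. \end{IEEEproof}

Let $\calM$ be a von Neumann algebra with a faithful normal tracial state $\tau$. The rank $\rk X$ of a matrix $X$ over $\calM$ is the value of $\mathrm{Tr}\otimes\tau$ on the projection onto the closure of its range. For $\calM=\mathbb C$ this is the usual rank. We use the following standard properties; see~\cite[Ch.~1]{lueck}.
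\begin{itemize}
\item An injective matrix with $k$ columns has rank $k$, and no matrix with $k$ columns has larger rank.
\item The rank of a product is at most the rank of either factor.
\item The rank of a block triangular matrix is at least the sum of the ranks of its diagonal blocks.
\item Rank is multiplicative under tensor products, taken over the tensor product algebra.
\end{itemize}
A \emph{representation of order $\rho$} over $\calM$ assigns to each letter $x$ a matrix $U_x$ with $\rho$ rows and a matrix $\Phi_x$ with $\rho$ columns, such that
\begin{equation}\label{eq:rep}
\Phi_yU_x=0\ \text{ whenever }x\dashv y,\qquad\rk(\Phi_xU_x)\ge1.
\end{equation}
The system $\fD$ has a representation of order $2$ with scalar entries, hence over every $\calM$. The points $0,1,*$ receive the columns $(1,0)^{\mathsf T},(0,1)^{\mathsf T},(1,-1)^{\mathsf T}$. The kernels $\{0\},\{1\},\{*\}$ receive the rows $(0,1),(1,0),(1,1)$.

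Let $\fS_i$ be $\rho_i$-regular for $i=1,\dots,k$, and let $r\ge\max_i\rho_i$. Their \emph{$r$-assembly} is the following error graph. To the letters of $\fS_i$, add $r-\rho_i$ \emph{padding symbols}, each separated in both directions from all other symbols of this component. Then take the disjoint union of the components, and permit all transitions between different components.

\begin{lemma}\label{lem:sum}
Let $G$ be the $r$-assembly of $\fS_1,\dots,\fS_k$.
\begin{enumerate}
\item If each $\fS_i$ has a representation of order $\rho_i$ over a common $\calM$, then $\Sigma(G)=\log r$.
\item If some product $\fS_{i_1}\times\dots\times\fS_{i_n}$ has a triangular list longer than $\rho_{i_1}\cdots\rho_{i_n}$, then $\Sigma(G)>\log r$.
\end{enumerate}
\end{lemma}
\begin{IEEEproof} See Appendix~\ref{app:sum}. \end{IEEEproof}

\subsection{Rank Functions and the Word Problem}
An \emph{instance} $(S,\calR,w)$ consists of a finite set $S$ with two distinct elements $e$ and $w$, and a set $\calR\subseteq S^3$ that contains $(g,e,g)$ and $(e,g,g)$ for all $g\in S$. It presents the semigroup with generators $S$ and relations $gg'=g''$ for $(g,g',g'')\in\calR$. We write $w\equiv e$ if $w$ equals $e$ in this semigroup.

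A $3\kappa$-regular system \emph{encodes} the instance if it has $\kappa$-element sets of points $V_1,V_2,V_3$ and $E_{ab}(g)$, for $ab\in\{12,23,13\}$ and $g\in S$, such that the following hold under every rank function of size $3\kappa$.
\begin{itemize}
\item[(E1)] $V_1\cup V_2\cup V_3$ spans $P$.
\item[(E2)] Any two of $V_a,V_b,E_{ab}(g)$ together span the third.
\item[(E3)] For $(g,g',g'')\in\calR$, any two of $E_{12}(g),E_{23}(g'),E_{13}(g'')$ together span the third.
\item[(E4)] $E_{12}(w)\cup E_{12}(e)$ spans $V_1$.
\end{itemize}

\begin{proposition}\label{prop:word}
Let the $3\kappa$-regular system $\fS$ encode an instance with $w\equiv e$. Then, for some $m$, the system $\fS\times\fD^m$ has no rank function of size $3\kappa2^m$.
\end{proposition}

\begin{IEEEproof}
\emph{Step 1: A diagram for the derivation.} We consider multigraphs whose vertices have colors in $\{1,2,3\}$. Each edge joins two different colors and has a label in $S$. A triangle is \emph{valid} if the labels of its sides $12$, $23$, $13$ form a triple in $\calR$. A \emph{diagram} is a multigraph built from one vertex by two operations:
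\begin{itemize}
\item[(O1)] attach a new vertex by a single edge;
\item[(O2)] add an edge that forms a valid triangle with two existing edges.
\end{itemize}
We claim that some diagram has two parallel edges, between vertices of colors $1$ and $2$, with the labels $w$ and $e$.

The \emph{reading} of a walk is its sequence of colors and labels. A \emph{triangle move} on a reading replaces two sides of a valid triangle by the third, or one side by the other two. If a diagram contains a walk with the old reading, it can be enlarged to contain a walk with the new reading and the same endpoints. The first kind of move uses (O2). The second uses (O1) and then (O2).

Associate with a word $g_1\cdots g_\ell$ the reading
\[
1\xrightarrow{g_1}2\xrightarrow{e}1\xrightarrow{g_2}2\xrightarrow{e}\cdots\xrightarrow{e}1\xrightarrow{g_\ell}2 .
\]
For $(g,g',g'')\in\calR$, consecutive readings in the following chain differ by one triangle move, which uses the triple shown on the right:
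\begin{align*}
&1\xrightarrow{g}2\xrightarrow{e}1\xrightarrow{g'}2\\
&1\xrightarrow{g}2\xrightarrow{e}1\xrightarrow{g'}3\xrightarrow{e}2&&(g',e,g')\\
&1\xrightarrow{g}2\xrightarrow{g'}3\xrightarrow{e}2&&(e,g',g')\\
&1\xrightarrow{g''}3\xrightarrow{e}2&&(g,g',g'')\\
&1\xrightarrow{g''}2&&(g'',e,g'').
\end{align*}
Thus triangle moves simulate each relation in both directions. Starting from an edge labeled $w$ and following a derivation of $w\equiv e$ proves the claim. Let $Y$ be the resulting diagram, and let $k$ be its number of vertices. It is connected, and exactly $k-1$ of its edges were created by (O1).

\emph{Step 2: Placing the diagram in a product.} Choose $j\ge1$ with $Q:=2^j\ge k$, and give the vertices of $Y$ distinct names in $\{0,1\}^j$. Let $m=3j$. Write the points of $\fD^m$ as $u=(u_1,u_2,u_3)$, with blocks of length $j$. Call $u$ \emph{binary} if it contains no $*$.

Suppose that $h$ is a rank function of size $3\kappa Q^3$ on $\fS\times\fD^m$. By Lemma~\ref{lem:fiber}, (E1)--(E4) hold in every fiber $P\times\{u\}$. Applying the lemma to a single factor $\fD$ gives a further rule.
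\begin{itemize}
\item[(L)] If $u,u',u''$ are distinct and agree outside one coordinate, then any two of $(p,u),(p,u'),(p,u'')$ span the third.
\end{itemize}
Let $Z_a$ be the set of points $u$ with exactly one $*$, located outside block $a$. Put $Z:=\bigcup_{a=1}^3V_a\times Z_a$. For $y\in\{0,1\}^j$, consider the letter of $\fD^m$ with the entries $y_i/(1-y_i)$ in block $a$ and $0/{*}$ elsewhere. These $Q$ letters are pairwise separated, and all their kernels contain $Z_a$. Lemma~\ref{lem:fiber} and~\eqref{eq:up} give $h(\{p\}\times Z_a)\le Q^3-Q$ for every $p$. Hence
\begin{equation}\label{eq:Z}
h(Z)\le3\kappa(Q^3-Q).
\end{equation}

Let $T$ be any set of points containing $Z$. Take binary $u,u'$ that differ in one coordinate, and let $u''$ have $*$ in that coordinate and agree with them elsewhere. If the coordinate is outside block $a$, then $V_a\times\{u''\}\subseteq Z$. By (L), $T$ spans $V_a\times\{u\}$ if and only if it spans $V_a\times\{u'\}$. For binary $u$, this property therefore depends only on $u_a$. When it holds, we call the pair $(a,u_a)$ \emph{covered}. We identify each vertex of $Y$ with the pair consisting of its color and its name.

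If the coordinate is outside both blocks $a$ and $b$, then $Z$ spans $E_{ab}(g)\times\{u''\}$ by (E2). By (L) again, whether $T$ spans $E_{ab}(g)\times\{u\}$ depends only on $(u_a,u_b)$ for binary $u$. When it does, we call an edge with label $g$ between $(a,u_a)$ and $(b,u_b)$ \emph{covered}.

\emph{Step 3: Counting.} Form $T$ from $Z$ as follows. Add one $\kappa$-element set to cover each of the $k-1$ edges created by (O1). Add another to cover each of the $3Q-k$ pairs $(a,y)$ that are not vertices of $Y$. By~\eqref{eq:Z},
\begin{equation}\label{eq:T}
h(T)\le3\kappa(Q^3-Q)+\kappa(3Q-1)=3\kappa Q^3-\kappa.
\end{equation}
A valid triangle whose vertices have the names $y_1,y_2,y_3$ is governed by (E3) in the fiber over $(y_1,y_2,y_3)$. By induction along the construction, every edge of $Y$ is covered. The two parallel edges then cover a vertex, by (E4). Since $Y$ is connected, (E2) shows that all its vertices are covered.

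Thus all $3Q$ pairs are covered. By (E1), $T$ spans $P\times\{u\}$ for every binary $u$. By (L) and induction on the number of stars, it spans every point. Regularity now gives $h(T)=3\kappa Q^3$, which contradicts~\eqref{eq:T}.
\end{IEEEproof}

\subsection{The Construction}\label{sec:con}
Given an instance, define a system $\fS(S,\calR,w)$ with the points $v_1,v_2,v_3$ and $g_{12},g_{23},g_{13}$ for $g\in S$. Index pairs are read in increasing order. Define the \emph{sides} and the \emph{relation lines} by
\[
L_{ab}:=\{v_a,v_b\}\cup\{g_{ab}:g\in S\},\qquad
\Lambda_{g,g',g''}:=\{g_{12},g'_{23},g''_{13}\}\quad\text{for }(g,g',g'')\in\calR.
\]
There are three kinds of letters:
\begin{itemize}
\item $(p,L_{ab})$ for every side and every $p\notin L_{ab}$;
\item $(v_a,\Lambda)$ for every $a$ and every relation line $\Lambda$;
\item the single letter $(w_{12},\Lambda_{e,e,e})$.
\end{itemize}

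\emph{Regularity.} Let $\{a,b,c\}=\{1,2,3\}$. The list $(v_a,L_{bc}),(v_b,L_{ac}),(v_c,L_{ab})$ is triangular. Every $g_{ab}$ lies on some relation line $\Lambda$, and the list $(g_{ab},L_{bc}),(v_a,\Lambda),(v_c,L_{ab})$ is triangular. So the system is $3$-regular.

\emph{Encoding.} Take $\kappa=1$, $V_a=\{v_a\}$ and $E_{ab}(g)=\{g_{ab}\}$, and let $h$ have size $3$. The first list above gives (E1). By~\eqref{eq:up}, sides and relation lines have rank at most $2$. For any two points of a triple in (E2) or (E3), some side contains one and misses the other. Such a pair has rank $2$ by~\eqref{eq:dec}, which gives (E2) and (E3). The last letter gives $h(\{e_{12},w_{12}\})=2$, and (E4) follows.

\emph{Representation.} Suppose that each $g\in S$ is assigned a unitary in $\calM$, also denoted by $g$. Suppose that $e=1$, that the relations $\calR$ hold, and that $w-1$ is injective. Let $\mathbf e_1,\mathbf e_2,\mathbf e_3$ be the standard columns. Assign columns to points and rows to kernels by
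\begin{equation}\label{eq:model}
v_a\mapsto\mathbf e_a,\qquad g_{ab}\mapsto\mathbf e_ag-\mathbf e_b\ \ (a<b),\qquad
L_{ab}\mapsto\mathbf e_c^{\mathsf T},\qquad\Lambda_{g,g',g''}\mapsto(1,g,g'').
\end{equation}
Each row annihilates the points of its kernel. For a relation line, the three products are $g-g$, $gg'-g''$ and $g''-g''$. For a letter of the first two kinds, the product of its row and its column is a unitary. For the last letter it is $w-1$. Hence~\eqref{eq:model} is a representation of order $3$.

We use the unsolvability of the word problem in the following form.
\begin{fact}[Novikov, Boone, Britton; see {\cite[Ch.~12]{rotman}}]\label{fact:boone}
There are a finitely presented torsion-free group $\Gamma$ and an algorithm that maps each Turing machine to a nonempty word $\omega$ in the generators and their inverses, such that $\omega=1$ in $\Gamma$ if and only if the machine halts.
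\end{fact}
Here $\Gamma$ is Boone's group for a universal machine. It is torsion-free because it is built from free groups by free products and HNN extensions.

\begin{IEEEproof}[Proof of Theorem~\ref{thm:one}]
Given $\mathsf M$, compute $\omega$ as in Fact~\ref{fact:boone}. Let $S$ contain $e$, the generators of $\Gamma$ and their inverses. Add a new symbol for each nonempty proper prefix of a relator and each nonempty prefix of $\omega$. Represent empty prefixes and complete relators by $e$, and let $w$ be the symbol of $\omega$. Let $\calR$ contain the triples $(g,e,g)$ and $(e,g,g)$, the triples $(s,s^{-1},e)$ and $(s^{-1},s,e)$ for generators $s$, and all triples (prefix, next letter, extended prefix). The semigroup so presented is $\Gamma$. Thus $w\equiv e$ if and only if $\mathsf M$ halts.

Let $\fS=\fS(S,\calR,w)$, and output the $3$-assembly $G$ of $\fS$ and $\fD$.

Suppose that $\mathsf M$ does not halt. Then $w$ has infinite order. Let $\calM$ be the group von Neumann algebra of $\Gamma$, acting on $\ell^2(\Gamma)$. A vector fixed by $w$ is constant on the infinite cosets of $\langle w\rangle$, so it is zero. Hence $w-1$ is injective, and~\eqref{eq:model} is a representation. Part~1 of Lemma~\ref{lem:sum} gives $\Sigma(G)=\log3$.

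Suppose that $\mathsf M$ halts. By Proposition~\ref{prop:word}, some $\fS\times\fD^m$ has no rank function of size $3\cdot2^m$. This system is $3\cdot2^m$-regular. Applying Proposition~\ref{prop:lp} to it gives a triangular list longer than $3\cdot2^{m+m'}$ in some $\fS\times\fD^{m+m'}$. Part~2 of Lemma~\ref{lem:sum} gives $\Sigma(G)>\log3$.
\end{IEEEproof}

\section{Proof of Theorem~\ref{thm:two}}\label{sec:two}
A \emph{binary linear system} has a finite set $\calZ$ of variables with values in $\{\pm1\}$, and finitely many equations $q$ of the form $\prod_{z\in\calZ_q}z=(-1)^{c_q}$. We may assume that the sets $\calZ_q$ are nonempty and cover $\calZ$. Its \emph{solution group} $\Gamma$ is generated by $\calZ$ and a central element $J$. The relations say that all generators have square $1$, that variables in a common equation commute, and that $\prod_{z\in\calZ_q}z=J^{c_q}$.

\begin{fact}[Slofstra~\cite{slofstra}]\label{fact:slof}
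It is undecidable, given a binary linear system, whether $J=1$ in its solution group.
\end{fact}

\begin{IEEEproof}[Proof of Theorem~\ref{thm:two}]
Let $\fS_\pm$ be the system of Section~\ref{sec:con} for $S=\{\pm1\}$ with its multiplication table, $e=+1$ and $w=-1$. It has $15+12+1=28$ letters. By~\eqref{eq:model}, it has a scalar representation of order $3$.

Given a linear system, put $\kappa=2^{|\calZ|+2}$. A \emph{selection} chooses for each equation $q$ a nonempty set $\calA_q$ of satisfying assignments of $\calZ_q$, with $|\calA_q|$ a power of two. There are finitely many selections. For each one, define the $\kappa$-element sets
\[
K_q:=\{(q,\alpha,i):\alpha\in\calA_q,\ 1\le i\le\kappa/|\calA_q|\}.
\]
Declare two distinct elements of $\bigcup_qK_q$ separated if they belong to the same $K_q$, or if their assignments disagree on a common variable. This is a weighted form of the usual graph of a linear system~\cite{atserias}. Regard it as a system $\fH$ with one letter for each point $x$, whose kernel consists of the points separated from $x$. Separation in $\fH$ is symmetric, and $\fH$ is $\kappa$-regular.

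Let $G$ be the $\kappa$-assembly of $\fH$, $\fS_\pm$ and $\fD$. Its one-way transitions lie among the $28+6=34$ letters of the last two systems. Each $K_q$ consists of $\kappa$ pairwise separated symbols. We show that $J\ne1$ if and only if some selection gives $\Sigma(G)=\log\kappa$. The theorem then follows from Fact~\ref{fact:slof}, since one can try all selections.

\emph{The case $J\ne1$.} Let $\calM$ be the group von Neumann algebra of $\Gamma$, cut down by the central projection $(1-J)/2$, with its normalized trace. The elements of $\calZ_q$ and $J$ generate a finite elementary abelian $2$-group $\Gamma_q$. Select the $|\Gamma_q|/2$ assignments $\alpha$ given by the characters of $\Gamma_q$ that send $J$ to $-1$. The spectral projection
\[
\Pi_{q,\alpha}:=\frac1{|\Gamma_q|}\sum_{g\in\Gamma_q}\alpha(g)\,g
\]
has trace $1/|\calA_q|$ in $\calM$. Two such projections are orthogonal if their assignments disagree on a variable. Split the $\kappa\times\kappa$ identity matrix into diagonal projections $\Delta_{q,i}$ of rank $|\calA_q|$. For $x=(q,\alpha,i)$, set $U_x=\Phi_x=\Delta_{q,i}\otimes\Pi_{q,\alpha}$. This is a representation of $\fH$ of order $\kappa$. Lemma~\ref{lem:sum} gives $\Sigma(G)=\log\kappa$.

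\emph{The case $J=1$.} Fix any selection. Let $S$ be the set of signed squarefree monomials whose variables lie in a single $\calZ_q$. Put $e=+1$ and $w=-1$. Let $(g,g',g'')\in\calR$ if some equation contains all their variables and $gg'=g''$ on all its satisfying assignments. In the semigroup so presented, $e$ is an identity, and the variables and $w$ satisfy the defining relations of $\Gamma$, with $w$ in place of $J$. Hence $w\equiv e$.

We verify that the $3\kappa$-regular system $\fH\times\fS_\pm$ encodes this instance. Let the variables of $g$ lie in $\calZ_q$. For $x\in K_q$, write $g(x)$ for the value of $g$ on the assignment of $x$. Define
\[
V_a^q:=K_q\times\{v_a\},\qquad E^q_{ab}(g):=\{(x,\,g(x)_{ab}):x\in K_q\}.
\]
First we show that the spans of these sets do not depend on $q$. Let $q,q'$ both contain the variables of $g$. Fix $s\in\{\pm1\}$, and put
\[
A=\{x\in K_q:g(x)=s\},\qquad A'=\{x\in K_{q'}:g(x)=s\}.
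\]
The elements of $K_q\setminus A$ are separated from each other and from all of $A\cup A'$. By~\eqref{eq:up} and~\eqref{eq:low}, every rank function of size $\kappa$ on $\fH$ satisfies
\[
h(A\cup A')\le|A|\le h(A).
\]
So $A$ spans $A'$, and by symmetry $A'$ spans $A$. In particular, $K_q$ and $K_{q'}$ span each other. By Lemma~\ref{lem:fiber}, under any rank function of size $3\kappa$ on the product, $V^q_a$ and $V^{q'}_a$ have the same span. The same holds for $E^q_{ab}(g)$ and $E^{q'}_{ab}(g)$.

We may therefore define $V_a$ and $E_{ab}(g)$ using arbitrary admissible equations, and check each of (E1)--(E4) using one common equation $q$. By Lemma~\ref{lem:fiber}, the corresponding property of $\fS_\pm$ holds in the fiber over each $x\in K_q$. This gives (E2)--(E4). It also gives (E1), because $K_q$ spans all the points of $\fH$.

Propositions~\ref{prop:word} and~\ref{prop:lp} now give a triangular list longer than $3\kappa2^m$ in some $\fH\times\fS_\pm\times\fD^m$. By Lemma~\ref{lem:sum}, $\Sigma(G)>\log\kappa$.
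\end{IEEEproof}

\appendices
\section{Proof of Corollary~\ref{cor}}\label{app:cor}
\begin{IEEEproof}
Part~1 follows from Theorem~\ref{thm:one} and~\eqref{eq:bls}.

For Part~2, we use the connection found in~\cite{nr}. Given $G$, take as outputs all pairs $(x,y)$ with $x\to y$. The first channel outputs a uniformly random pair whose first entry is the input. The second outputs a uniformly random pair whose second entry is the input. Each channel alone reveals its input. An input word $x$ of the first channel and an input word $y$ of the second have a common possible output if and only if $x_i\to y_i$ for all $i$. The zero-error codes for the compound channel are therefore exactly the error-detecting codes for $G$.

For Part~3, a computable bound would allow us to decide $\Sigma(G)>\log3$ by a finite search.

For Part~4, apply Theorem~\ref{thm:one} to a machine that searches for a contradiction in ZFC. If ZFC is consistent, then $\Sigma(G)=\log3$. The theorem is provable in ZFC, so a ZFC proof of this equality would prove the consistency of ZFC. G\"odel's second incompleteness theorem excludes this.
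\end{IEEEproof}

\section{Proof of Lemma~\ref{lem:fiber}}\label{app:fiber}
\begin{IEEEproof}
Monotonicity and submodularity are inherited. Choose a triangular list $y^1,\dots,y^{\rho'}$ in $\fS'$ with $\pt(y^1)=p'$. Inequality~\eqref{eq:dec} for a letter $x$ follows from the same inequality for $(x,y^1)$.

Choose also a triangular list $x^1,\dots,x^\rho$ in $\fS$. The letters $(x^s,y^t)$ with $t\ge2$, in lexicographic order, form a triangular list of length $\rho(\rho'-1)$. All their kernels contain $P\times\{p'\}$. By~\eqref{eq:up}, $h(P\times\{p'\})\le\rho$.
\end{IEEEproof}

\section{Proof of Lemma~\ref{lem:sum}}\label{app:sum}
\begin{IEEEproof}
In component $i$, a triangular list of $\rho_i$ letters followed by the padding symbols is a triangular list of length $r$. Call it a \emph{padded list}. By~\eqref{eq:tri}, $\Sigma(G)\ge\log r$.

For Part~1, extend each representation to order $r$ by adding zero entries. Represent the padding symbols by the unused standard columns and rows. No symbols in different components are separated, so~\eqref{eq:rep} holds on all of $G$. For a word $x\in\calX^n$, put $U_x=\bigotimes_iU_{x_i}$ and $\Phi_x=\bigotimes_i\Phi_{x_i}$. These matrices satisfy~\eqref{eq:rep} over the $n$-th tensor power of $\calM$.

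If $x^1,\dots,x^M$ is triangular, then the block matrix $(\Phi_{x^t}U_{x^s})_{t,s}$ is triangular, and each diagonal block has rank at least $1$. Its rank is thus at least $M$. It is also the product of a matrix with $r^n$ columns and a matrix with $r^n$ rows. Hence $M\le r^n$, and so $N(G,n)\le r^n$.

For Part~2, take the lexicographic product of padded lists of the components $i_1,\dots,i_n$. It has $r^n$ words. Delete the $\rho_{i_1}\cdots\rho_{i_n}$ words that contain no padding symbol, and put the given longer list in front. Every inserted word is separated from every retained word at a coordinate where the latter has a padding symbol. The result is a triangular list of more than $r^n$ words, and~\eqref{eq:tri} completes the proof.
\end{IEEEproof}

\end{document}
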